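\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand\QQ{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\PR{{\mathbb P}}
\newcommand\Le{{\mathbb L}}
\newcommand\cE{{\mathscr E}}
\newcommand\cO{{\mathscr O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Zero-cycles on elliptic threefolds]
{Zero-cycles and motives of elliptic threefolds of geometric genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generalized Bloch conjecture for zero-cycles on a class of complex threefolds fibred by curves of genus one over an arbitrary surface. The class contains all non-isotrivial fibrations with torsion-free projective monodromy. If such a threefold has no holomorphic $3$-forms, its zero-cycles are supported on a surface and its third cohomology is supported on a divisor. If it has no $2$-forms either, its motive is finite-dimensional. The main step is Bloch's conjecture for every abelian variety over $\CC(t)$ whose local monodromy at some point is $-1$.
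\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex threefold. Gorchinskiy and Guletski\u\i{} \cite{GG} showed that zero-cycles on $X$ are representable exactly when the motive of $X$ is built from Lefschetz motives and twisted Picard motives. It remains to decide when this happens. The generalized Bloch conjecture predicts that $CH_0(X)$ is supported on a surface if $h^{3,0}(X)=0$, and is representable if also $h^{2,0}(X)=0$. The first assertion implies Grothendieck's generalized Hodge conjecture for $H^3(X)$.

Certain threefolds fibred by surfaces with $p_g=0$ were treated in \cite{GG}. Bloch's conjecture for surfaces has since been proved in the preprint \cite{OA}. Barbieri-Viale \cite{BV} deduced the conjecture for threefolds with a pencil of surfaces with $p_g=0$ and for uniruled threefolds. He also settled threefolds with a smooth minimal model of Kodaira dimension zero.

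This paper concerns fibrations $\pi:X\to B$ by curves of genus one over a surface. Every threefold of Kodaira dimension two is birational to one. Suppose that the invariant $j\in\CC(B)$ is not constant, and let $\Gamma$ be the smooth projective curve whose function field is the algebraic closure of $\CC(j)$ in $\CC(B)$. We say that $\pi$ \emph{has no elliptic points} if the ramification indices of $j:\Gamma\to\PR^1$ are divisible by $3$ over $0$ and by $2$ over $1728$. This holds whenever the monodromy group has torsion-free image in $PSL_2(\mathbb Z)$. For instance, it holds if the Jacobian of the generic fibre has rational $2$-torsion $(\mathbb Z/2)^2$, or a rational point of finite order at least $4$.

We prove the conjecture for all these fibrations (Theorem \ref{main} and Corollary \ref{motive}). More precisely, $h^{3,0}(X)=0$ forces
$$
CH_0(X)_{\QQ}\cong CH_0(B)_{\QQ},
$$
unless the Jacobian comes from an elliptic surface over $\Gamma$. In that case the Albanese kernel of this surface has to be added. The surface $B$, the singular fibres and the multiple fibres of $\pi$ are otherwise arbitrary, and $X$ need not be covered by surfaces with $p_g=0$. The preprint \cite{OA} is used only for $B$ itself, in the last step of Corollary \ref{motive}. There is also a version in all dimensions (Theorem \ref{higher}).

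The proof rests on Theorem \ref{conics}. Take an abelian variety over $\CC(t)$ which contributes no holomorphic $2$-forms and has monodromy $-1$ at infinity. We show that its fibres are generated by sections defined over the conics $y^2=t-x$. The sections come from the Lefschetz theorem on $(1,1)$-classes. Since the fibre product of two such conics is rational, they give rational equivalences on threefolds.

The family of twists by $t-x$ is Katz's middle convolution \cite{Ka}, whose Hodge numbers were computed in \cite{DS}. Convolutions with a single Hodge number were exploited, for a different purpose, in \cite{LLL}. Passing to the Jacobian fibration is the device of Bloch, Kas and Lieberman \cite{BKL}. The group in Section \ref{s-products} is a variant of those used in \cite{RS}.

These results fall short of the conjecture for all threefolds. We do not treat isotrivial fibrations or fibrations with elliptic points, such as a general Weierstrass fibration. Nor do we obtain anything new on the motives of $K3$ surfaces, a goal mentioned in \cite{GG}.

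Section \ref{s-hodge} collects facts on Hodge bundles, and Section \ref{s-conics} constructs the sections. In Sections \ref{s-products} and \ref{s-threefolds} we turn them into relations between zero-cycles. The last section contains the applications.

\section{Some lemmas on Hodge bundles}\label{s-hodge}

All varieties are over $\CC$, and Chow groups have rational coefficients. For smooth projective varieties, $CH_0$ is a birational invariant, and it is spanned by the points of any dense open subset.

Let $\Gamma$ be a smooth projective connected curve, $K=\CC(\Gamma)$, and $\iota:U\to\Gamma$ a dense open subset, which we shrink when needed. A \emph{variation of weight $w$} will mean a direct summand $V$ of the variation of Hodge structure $R^wf_*\QQ$, where $f$ is smooth and projective of relative dimension $w$ over $U$. An abelian variety $A$ over $K$ gives a variation $H^1(A)$ of weight one. A quadratic extension of $K$ gives a variation of weight zero and rank one.

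Take Deligne's extension of $V\otimes\cO_U$ to $\Gamma$ whose residues have eigenvalues in $(-1,0]$. Let $\cE(V)$ be the subbundle which extends $F^w$. We use four standard facts.

\begin{enumerate}
\item[(a)] The group $H^i(\Gamma,\iota_*V)$ is a pure Hodge structure of weight $w+i$, and
$$
F^{w+1}H^i(\Gamma,\iota_*V)_{\CC}=H^{i-1}(\Gamma,\omega_\Gamma\otimes\cE(V))
$$
for $i=1,2$, see \cite{Zu}.
\item[(b)] If $f:Y\to\Gamma$ is surjective and $Y$ is smooth projective of dimension $w+1$, then $f_*\omega_Y=\omega_\Gamma\otimes\cE(R^wf_*\QQ)$, see \cite{Ko}.
\item[(c)] The bundle $\cE(V)$ is nef, by (b) and \cite{Fu}.
\item[(d)] If $H^1(\Gamma,\iota_*H^1(A))$ contains a non-zero rational class of type $(1,1)$, then $A(K)$ contains a point of infinite order.
\end{enumerate}

Fact (d) is the Poincar\'e--Lefschetz theorem that the classes of sections span the Hodge classes, see \cite{Zu}. For a Jacobian it is the Lefschetz theorem on the associated surface. The general case follows because the class map is functorial and $A$ is an isogeny factor of a Jacobian.

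\begin{lemma}\label{bundles}
Let $V$ and $V'$ be variations.
\begin{enumerate}
\item If at every point of $\Gamma$ one of them has unipotent monodromy, then $\cE(V\otimes V')=\cE(V)\otimes\cE(V')$.
\item If this holds except at one point $x$, where both have monodromy $-1$, then $\cE(V\otimes V')=\cE(V)\otimes\cE(V')(-x)$.
\item If $V$ has monodromy $-1$ at a point $x$, then every quotient bundle $Q$ of $\cE(V)$ satisfies $\deg Q\ge\frac12\rk Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of residues add in a tensor product. Where one factor is unipotent, they remain in $(-1,0]$. Where both monodromies are $-1$, they are all equal to $-1$, so the extension has to be multiplied by a local parameter. The top Hodge piece of $V\otimes V'$ is the product of the top pieces. This proves (1) and (2).

For (3), choose a finite cover $\nu:\Gamma'\to\Gamma$ such that $\nu^*V$ is unipotent everywhere. Its ramification indices over $x$ are even. The eigenvalues of the residues of $V$ are non-positive, and equal to $-\frac12$ at $x$. Hence
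$$
\cE(\nu^*V)\subset(\nu^*\cE(V))(-\tfrac12\nu^*x).
$$
The two bundles have the same rank and the first is nef. So the second is nef, which gives the inequality.
\end{proof}

\section{Abelian varieties generated by conics}\label{s-conics}

Here $\Gamma=\PR^1$ and $K=\CC(t)$. For $x\in\CC$, let $D_x$ be the smooth projective curve $y^2=t-x$. Let $\chi_x$ be the corresponding variation of rank one, ramified at $x$ and $\infty$. Then $\cE(\chi_x)=\cO(1)$.

We call a point $s\in A(\CC(D_x))$ \emph{odd} if the involution $p\mapsto\bar p$ of $D_x$ over $\PR^1$ sends it to $-s$. If $A$ has good reduction at $u$ and $p\in D_x$ lies over $u$, then $s$ has a value $s(p)\in A_u$.

\begin{theorem}\label{conics}
Let $A$ be an abelian variety over $\CC(t)$ and $M=H^1(A)$. Suppose that $M$ has monodromy $-1$ at $\infty$ and that
$$
H^0(\PR^1,\omega_{\PR^1}\otimes\cE(M))=0.
$$
Then, for all but finitely many $u\in\CC$, the group $A_u(\CC)$ is generated by values of odd points of $A$ over the curves $D_x$. If $A$ has no isotrivial factor, then for each such $u$ it is enough to use those $x$ which lie outside any given finite set.
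\end{theorem}

\begin{proof}
We first separate the part of $A$ generated by moving sections. Let $\Omega$ be an algebraic closure of $\CC(\xi)$, with $\xi$ an indeterminate. An odd point $s$ of $A$ over $\Omega(t,\sqrt{t-\xi})$ is defined over $\CC(T)(t,\sqrt{t-\xi})$, for some smooth projective curve $T$ with $\xi\in\CC(T)\subset\Omega$. It is thus a $K$-morphism $s:W\to A$, where $W$ is the double cover $y^2=t-\xi$ of $T_K$. This cover is ramified, so $W$ is geometrically connected. Therefore $s$ induces a homomorphism $\Pic^0(W)\to A$.

Let $A_1$ be the sum of the images of all these homomorphisms. Finitely many maps $s_i:W_i\to A$ suffice to produce it. Spread them out over an open set $U\subset\CC$ such that
$$
\prod_i\Pic^0(W_{i,u})\longrightarrow A_{1,u}
$$
is surjective for every $u\in U$. The group $\Pic^0(W_{i,u})$ is generated by differences of points in any dense open subset of $W_{i,u}$. We may thus use only points $(z,y)$ for which $x=\xi(z)$ avoids $u$, $\infty$ and a given finite set. Keeping $z$ fixed and varying $t$ gives a copy of $D_x$ through such a point. The restriction of $s_i$ to it is an odd point of $A$. This proves both assertions for $A_1$.

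Let $A_2\subset A$ be a complement of $A_1$ up to isogeny, and put $M_2=H^1(A_2)$. If $s:W\to A_2$ is as above, the image of $\Pic^0(W)$ lies in the finite group $A_1\cap A_2$. So $s$ is geometrically constant, and being odd it satisfies $2s=0$. Hence the twist of $A_2$ by $t-\xi$ has only torsion points over $\Omega(t)$.

The variety $A_2$ is defined over $k_0(t)$ for a countable subfield $k_0\subset\CC$. Choose $x\in U$ transcendental over $k_0$. There is an isomorphism $\Omega\cong\CC$ over $k_0$ which sends $\xi$ to $x$. So the twist of $A_2$ by $t-x$ has only torsion points over $\CC(t)$. By (d), the group
$$
H=H^1(\PR^1,\iota_*(M_2\otimes\chi_x))
$$
contains no non-zero rational class of type $(1,1)$. On the other hand, Lemma \ref{bundles}(2) gives $\cE(M_2\otimes\chi_x)\cong\cE(M_2)$. By (a) and the hypothesis, all of $H$ is of type $(1,1)$. Therefore $H=0$.

Let $n=\rk M_2$. Let $T_1,\dots,T_m$ be the monodromies of $M_2$ at its finite singular points $a_1,\dots,a_m$, chosen so that $T_1\cdots T_m=-1$. The system $M_2\otimes\chi_x$ has monodromy $-1$ at $x$, so its $H^0$ and $H^2$ vanish. It is unramified at $\infty$. The Euler characteristic formula gives
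$$
0=\dim H=\sum_i\rk(T_i-1)+n-2n.
$$
We also have the identity
$$
-2=T_1\cdots T_m-1=\sum_i(T_i-1)T_{i+1}\cdots T_m.
$$
It shows that the subspaces $\im(T_i-1)$ span the fibre of $M_2$. Their dimensions add up to $n$, so their sum is direct. If $e_i$ are the projectors onto the summands, the identity becomes
$$
(T_i-1)T_{i+1}\cdots T_m=-2e_i\qquad\text{for all }i.
$$
Descending induction on $i$ yields $T_i=1-2e_i$. Thus $M_2$ is a direct sum of copies of the local systems $\chi_{a_i}$.

By the theorem of the fixed part \cite[\S4]{De}, the variety $A_2$ is isogenous to a product of twists, by the functions $t-a_i$, of constant abelian varieties. In particular, it is isotrivial. Every point of a good fibre of such a twist is the value of an odd point over $D_{a_i}$. Since $A=A_1+A_2$, the theorem follows.
\end{proof}

This gives Bloch's conjecture for the piece of a surface cut out by $A$. No assumption is made on the rest of the surface.

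\begin{corollary}
Let $S\to\PR^1$ be a smooth projective fibred surface. Let $A$ be an abelian subvariety of the Jacobian of the generic fibre satisfying the hypotheses of Theorem \ref{conics}. Then $A_u(\CC)\to CH_0(S)$ is zero for all but finitely many $u$.
\end{corollary}

\begin{proof}
An odd point $s$ defines a family of zero-cycles on $S$ parametrized by the rational curve $D_x$. Hence $s(p)=s(\bar p)=-s(p)$ in $CH_0(S)$.
\end{proof}

\section{Zero-cycles on families of products}\label{s-products}

Let $\Gamma$ be arbitrary again, and let $A$, $A'$ be abelian varieties over $K$ with good reduction on $U$. Define $Z_U(A,A')$ to be the quotient of
$$
\bigoplus_{u\in U}A_u(\CC)\otimes A'_u(\CC)\otimes\QQ
$$
by the span of the elements
\begin{equation}\label{relation}
\sum_{p\in D}{\rm ord}_p(f)\;s(p)\otimes s'(p).
\end{equation}
Here $D$ is a smooth projective connected curve finite over $\Gamma$, the points $s$ and $s'$ lie in $A(\CC(D))$ and $A'(\CC(D))$, and the divisor of $f\in\CC(D)^*$ lies over $U$.

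This group does not change if both varieties are twisted by the same $\gamma\in\cO(U)^*$. Indeed, each fibre changes by an identification defined up to sign, and the two signs cancel in the tensor product. Replacing $\CC(D)$ by $\CC(D)(\sqrt\gamma)$ multiplies (\ref{relation}) by $1$ or $2$ and makes it a relation for both pairs.

\begin{lemma}\label{product}
Let $C$ and $C'$ be smooth projective geometrically connected curves over $K$, with good reduction on $U$. Let $Y$ be a smooth projective threefold containing their fibre product over $U$ as an open subset. For abelian subvarieties $A\subset\Pic^0(C)$ and $A'\subset\Pic^0(C')$, the exterior product on the fibres defines a homomorphism
$$
Z_U(A,A')\longrightarrow CH_0(Y).
$$
\end{lemma}

\begin{proof}
Given $D$, $s$, $s'$ and $f$, let $Y_D$ be a smooth projective model of $Y\times_\Gamma D$, unchanged over $U$ and mapping to $Y$ and $D$. By Tsen's theorem, $s$ and $s'$ are represented by divisors on the two curves over $\CC(D)$. Spread them out and pull them back. Their product extends to a class $z\in CH_1(Y_D)$. For $p$ over $U$, the restriction of $z$ to the fibre at $p$ is $s(p)\times s'(p)$. Now intersect $z$ with the divisor of $f$ on $Y_D$ and push forward to $Y$.
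\end{proof}

\begin{theorem}\label{vanishing}
Let $A$ be an abelian variety and $E$ a non-isotrivial elliptic curve over $K$. Put $M=H^1(A)$ and $L=H^1(E)$. Suppose that at each point of $\Gamma$ the monodromy of $M$ or of $L$ is unipotent up to sign. If
$$
H^0(\Gamma,\omega_\Gamma\otimes\cE(M\otimes L))=0,
$$
then $Z_U(A,E)=0$ for every sufficiently small $U$.
\end{theorem}

\begin{proof}
We may assume $A\ne0$. We may also twist $A$ and $E$ simultaneously, since this does not change $M\otimes L$. Any set with an even number of points is the branch locus of such a twist. Let $\Sigma$ be the set of points where neither $M$ nor $L$ is unipotent.

Two observations will be used in both cases below. First, $\deg\cE(L)\ge1$, because this degree is $\chi(\cO)$ of a non-isotrivial elliptic surface. Second, if $\deg\cE(M\otimes L)>0$, then the hypothesis and Riemann--Roch force $\Gamma=\PR^1$. All summands of $\cE(M\otimes L)$ then have degree at most one.

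\smallskip
\emph{The set $\Sigma$ has an even number of points.} After a twist branched along $\Sigma$, Lemma \ref{bundles}(1) gives $\cE(M\otimes L)=\cE(M)\otimes\cE(L)$. This has positive degree, as $\cE(M)$ is nef. Hence $\Gamma=\PR^1$, $\cE(L)=\cO(1)$ and $\cE(M)$ is trivial.

By (a), $H^2(\PR^1,\iota_*M)$ has dimension $\rk M$. So $M$ is constant, and $A$ is isogenous to a constant abelian variety. In particular, each $a\in A_u(\CC)$ is the value of a point of $A(K)$. The elliptic surface of $E$ is rational. For $e\in E_u$, choose an irreducible rational curve on it which joins $e$ to the origin of $E_{u'}$, for some $u'\in U$ different from $u$. On the normalization of this curve, relation (\ref{relation}) gives $a\otimes e=0$.

\smallskip
\emph{The set $\Sigma$ has an odd number of points.} Choose a point, called $\infty$, where $A$ and $E$ have good reduction. After a twist branched along $\Sigma\cup\{\infty\}$, both $M$ and $L$ have monodromy $-1$ at $\infty$, and
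$$
\cE(M\otimes L)=\cE(M)\otimes\cE(L)(-\infty).
$$
By Lemma \ref{bundles}(3) this has positive degree, so $\Gamma=\PR^1$. By the same statement, all summands of $\cE(M)$ have degree at least one. It follows that $\cE(M)$ and $\cE(L)$ are sums of copies of $\cO(1)$. Theorem \ref{conics} therefore applies to both $A$ and $E$.

Thus $Z_U(A,E)$ is spanned by elements $s(p)\otimes s'(p')$, where $s$ and $s'$ are odd points over $D_x$ and $D_{x'}$, and $p$, $p'$ lie over the same $u\in U$. Since $E$ is not isotrivial, we may take $x'\ne x,u$. The normalization $D$ of $D_x\times_{\PR^1}D_{x'}$ is the conic
$$
y^2-y'^2=x'-x.
$$
So the difference of the points $(p,p')$ and $(p,\bar p')$ is a principal divisor on $D$. For this divisor, (\ref{relation}) reads $2\,s(p)\otimes s'(p')=0$.
\end{proof}

\section{Threefolds fibred by curves of genus one}\label{s-threefolds}

Let $\pi:X\to B$ be a surjective morphism of smooth projective varieties whose general fibre is a connected curve. Put
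$$
N(X)=\ker(\pi_*:CH_0(X)\to CH_0(B)).
$$
Let $B^\circ$ be any dense open subset over which $\pi$ is smooth.

\begin{lemma}\label{jacobian}
There is a splitting $CH_0(X)\cong CH_0(B)\oplus N(X)$ whose first summand is supported on a divisor. The group $N(X)$ is spanned by cycles of degree zero on fibres over $B^\circ$. If the fibres have genus one and $J$ is a smooth projective model of the Jacobian fibration, then $X$ dominates $J$ and $N(X)\cong N(J)$.
\end{lemma}

\begin{proof}
Let $H$ be a very ample divisor, of degree $d$ on the fibres. The map $\beta\mapsto\frac1dH\cdot\pi^*\beta$ is a section of $\pi_*$. So $N(X)$ is spanned by the classes $[p]-\frac1dH\cdot\pi^*\pi_*[p]$, with $p$ over $B^\circ$.

In genus one, $p\mapsto d[p]-H|_{X_{\pi(p)}}$ defines a finite \'etale map $\varphi$ from $X$ to $J$ over $B^\circ$, of degree $d^2$. On each fibre it is an isogeny after a choice of origin. Hence $\varphi_*\varphi^*$ and $\varphi^*\varphi_*$ are multiplication by $d^2$ on the generators just found.
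\end{proof}

\begin{theorem}\label{main}
Let $\pi:X\to B$ be a smooth projective threefold fibred by curves of genus one, with non-constant $j$-invariant and no elliptic points. Let $K=\CC(\Gamma)$ be the algebraic closure of $\CC(j)$ in $F=\CC(B)$. Suppose that $h^{3,0}(X)=0$.
\begin{enumerate}
\item If the Jacobian of the generic fibre does not descend to $K$, then $\pi_*:CH_0(X)\to CH_0(B)$ is an isomorphism.
\item If it descends to an elliptic curve over $K$, with elliptic surface $S\to\Gamma$, then $N(X)\cong N(S)$.
\end{enumerate}
In both cases $CH_0(X)$ is supported on a surface.
\end{theorem}

\begin{proof}
By Lemma \ref{jacobian} we may replace $X$ by $J$, which also has no holomorphic $3$-forms. We may assume that $B\to\Gamma$ is a morphism. Its generic fibre $C$ is geometrically connected.

Let $E$ be any elliptic curve over $K$ with invariant $j$. By Kodaira's table, the absence of elliptic points means that all fibres of $E$ have type $I_n$ or $I_n^*$, with $n\ge0$. So $L=H^1(E)$ is unipotent up to sign everywhere. The generic fibre of $J$ is the twist of $E_F$ by some $\delta\in F^*$.

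\smallskip
(1) Here $\delta\notin K^*F^{*2}$. The double cover $\tilde C\to C$ defined by $\sqrt\delta$ is therefore geometrically connected. Let $\sigma$ be its involution, put
$$
A=\im\bigl(1-\sigma:\Pic^0(\tilde C)\to\Pic^0(\tilde C)\bigr),
$$
and let $M=H^1(A)$. Let $Y$ be a smooth projective model of $\tilde C\times_KE$. Then $J$ is birational to the quotient of $Y$ by $(\sigma,-1)$, and its holomorphic $3$-forms are the invariant ones on $Y$. By (b),
$$
H^0(\Gamma,\omega_\Gamma\otimes\cE(M\otimes L))=H^{3,0}(J)=0.
$$
Theorem \ref{vanishing} and Lemma \ref{product} show that
$$
([c]-[\sigma c])\times([e]-[0])=0\quad\text{in }CH_0(Y)
$$
for all $u\in U$, $c\in\tilde C_u$ and $e\in E_u$.

Let $b$ lie in a small dense open subset of $B$, and let $c$ lie over $b$. The quotient map identifies $\{c\}\times E_u$ with $J_b$. It sends the cycle above to $[e]-[-e]=2([e]-[0])$ on $J_b$. These classes span $N(J)$, so $N(J)=0$.

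\smallskip
(2) Choose $E$ so that $J$ is a model of $C\times_KE$, and put $A=\Pic^0(C)$. As before, (b) and Theorem \ref{vanishing} give $Z_U(A,E)=0$.

Let $R\subset B$ be any irreducible curve which meets $B^\circ$ and has positive degree $r$ over $\Gamma$. Shrink $U$ so that $R_u\subset B^\circ$ for $u\in U$. Applying Lemma \ref{product} to $r[c]-R_u\in A_u$, we get
$$
[c]\times([e]-[0])=\tfrac1r\,R_u\times([e]-[0])\quad\text{in }CH_0(J).
$$
Thus $N(J)$ is spanned by cycles on fibres over $R\cap B^\circ$. Moreover, the correspondence $e\mapsto\frac1rR_u\times[e]$ induces a surjection $N(S)\to N(J)$. The projection $J\dashrightarrow S$ gives a left inverse, so this map is an isomorphism.

In both cases the last assertion follows from Lemma \ref{jacobian}.
\end{proof}

\section{Applications}

\begin{corollary}\label{motive}
Let $X$ be as in Theorem \ref{main}. Then $H^3(X,\QQ)$ is supported on a divisor. If also $h^{2,0}(X)=0$, then zero-cycles on $X$ are representable, and
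$$
M(X)\cong{\mathbf 1}\oplus M^1(X)\oplus\Le^{\oplus b_2}\oplus(M^1(P)\otimes\Le)\oplus(\Le^2)^{\oplus b_2}\oplus M^5(X)\oplus\Le^3.
$$
Here $M^1$ and $M^5$ denote Picard and Albanese motives, and $P$ is isogenous to the intermediate Jacobian of $X$. In particular, $M(X)$ is then finite-dimensional.
\end{corollary}

\begin{proof}
Let $CH_0(X)$ be supported on a surface $W$. By \cite{BS}, $\Delta_X=Z_1+Z_2$, where $Z_1$ is supported on $D\times X$ for a divisor $D$, and $Z_2$ comes from a cycle $\tilde Z_2$ on $X\times\tilde W$ for a resolution $\tilde W$ of $W$.

Take $\alpha\in H^3(X,\QQ)$. The class $Z_1^*\alpha$ is supported on $D$. By the weak Lefschetz theorem, $\alpha|_{\tilde W}$ is supported on a general hyperplane section $H$ of $\tilde W$. So $Z_2^*\alpha$ is supported on the projection of $|\tilde Z_2|\cap(X\times H)$, which has dimension at most two. This proves the first assertion.

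Now let $h^{2,0}(X)=0$. In case (2) of the theorem, $X$ dominates $S$. Hence
$$
0=p_g(S)=\deg\cE(L)+g(\Gamma)-1,
$$
so $S$ is rational and $N(S)=0$. Thus $CH_0(X)\cong CH_0(B)$ in both cases.

We have $p_g(B)=0$. By \cite{BKL} if $B$ is not of general type, and by \cite{OA} in general, the Albanese map is an isomorphism on zero-cycles of degree zero on $B$. So $CH_0(X)$ is supported on a curve. The decomposition follows from the criterion of \cite[Theorem 8]{GG}.
\end{proof}

Theorem \ref{main} extends to fibre products of any dimension, by slicing them into threefolds.

\begin{theorem}\label{higher}
Let $B$ be a surface and $F=\CC(B)$. For $i=1,\dots,r$ let $E_i$ be the elliptic curve
$$
y_i^2=\delta_i\,x_i(x_i-1)(x_i-\lambda_i),\qquad\delta_i\in F^*,\quad\lambda_i\in F\smallsetminus\CC.
$$
Let $X$ be a smooth projective model of $E_1\times_F\dots\times_FE_r$. If $p_g(X)=0$, then $CH_0(X)$ is supported on a divisor.
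\end{theorem}

\begin{proof}
Fix constants $c_2,\dots,c_r\ne0,1$, and put
$$
\delta=\delta_1\prod_{i\ge2}\delta_i\,c_i(c_i-1)(c_i-\lambda_i).
$$
Let $J_c$ be a smooth projective model of the threefold
$$
y^2=\delta\,x_1(x_1-1)(x_1-\lambda_1).
$$
We claim that $h^{3,0}(J_c)=0$.

A rational form of top degree is holomorphic exactly when it is square integrable. Put
$$
\Phi(\lambda)=\int_{\CC}|x(x-1)(x-\lambda)|^{-1}\,d^2x.
$$
This function is positive and continuous away from $0$ and $1$, grows logarithmically at these points, and satisfies $\Phi(1/\lambda)=|\lambda|\Phi(\lambda)$. Hence $(1+|\lambda|)\Phi(\lambda)$ is bounded below by a positive constant. For every $\epsilon>0$ it is bounded above by a multiple of $|\lambda|^\epsilon+|\lambda|^{-\epsilon}+|\lambda-1|^{-\epsilon}$.

A holomorphic $3$-form on $J_c$ has the shape $\eta\wedge dx_1/y$, where $\eta$ is a rational $2$-form on $B$ and $|\eta|^2\Phi(\lambda_1)/|\delta|$ is integrable. Since $|c_i-\lambda_i|$ is at most a constant times $1+|\lambda_i|$, the density
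$$
\Psi=|\eta|^2\prod_{i=1}^r|\delta_i|^{-1}(1+|\lambda_i|)^{-1}
$$
is integrable too.

Pass to a model of $B$ on which the $\lambda_i$ are morphisms to $\PR^1$ and the divisors of $\eta$, $\delta_i$, $\lambda_i$, $\lambda_i-1$ have normal crossings. Locally $\Psi$ is comparable to $|z_1|^a|z_2|^b$ times a volume form, with $a,b>-2$. It stays integrable after multiplication by small powers of $|\lambda_i|^{\pm1}$ and $|\lambda_i-1|^{-1}$. Therefore $|\eta|^2\prod_i\Phi(\lambda_i)/|\delta_i|$ is integrable. This means that $\eta\wedge\bigwedge_idx_i/y_i$ is holomorphic on $X$. So $\eta=0$, as claimed.

Fix a general very ample curve $R\subset B$, independent of $c$. All the $\lambda_i$ are non-constant on $R$, so $R$ meets the locus of good reduction of every $J_c$. By the proof of Theorem \ref{main}, the group $N(J_c)$ is spanned by cycles on fibres over any dense open subset of $R$.

Let $\varepsilon=\prod_i(1-\sigma_{i*})$ act on $CH_0(X)$, where $\sigma_i$ changes the sign of $y_i$. Take a point $p=(e_1,\dots,e_r)$ on a smooth fibre, with all $y_i$ finite and non-zero, and put $c_i=x_i(p)$. The threefold $Y_c\subset X$ given by $x_i=c_i$, $i\ge2$, maps to $J_c$ by $y=y_1\cdots y_r$. This map is the quotient by the even sign changes. Let $q$ be the image of $p$.

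Pull back from $J_c$ to $Y_c$, push forward to $X$ and apply $\varepsilon$. This sends $[q]-[-q]\in N(J_c)$ to $2^r\varepsilon[p]$. Hence $\varepsilon[p]$ is supported over $R$. On the fibre through $p$ we have
$$
\varepsilon[p]=2^r([e_1]-[0])\times\dots\times([e_r]-[0]),
$$
which equals $2^r[p]$ modulo cycles on the divisors $e_i=0$. So $CH_0(X)$ is supported on the union of these divisors and the preimage of $R$.
\end{proof}

The following example shows that the threefolds of Theorem \ref{main} need not belong to the classes treated in \cite{GG} or \cite{BV}.

\begin{example}
Put $\delta=v(v-1)(v-t)$, and let $q(v,t)$ be a general polynomial of bidegree $(2,2k-1)$, with $k\ge3$. Let $B$ be a smooth model of $w^2=\delta q$. This is a double cover of $\PR^1\times\PR^1$ branched along a nodal curve of bidegree $(6,2k)$. So $B$ is of general type and $p_g(B)=2(k-1)$. Let $X\to B$ be a smooth projective model of
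$$
y^2=\delta\,x(x-1)(x-t).
$$
It has Kodaira dimension two and no elliptic points.

Every holomorphic $3$-form on $X$ is odd in $y$. It is therefore a sum of forms from the quotients by $w\mapsto-w$ and $(w,y)\mapsto(-w,-y)$. These quotients are birational to the hypersurfaces
$$
y^2=\delta\,x(x-1)(x-t)\qquad\text{and}\qquad y^2=q\,x(x-1)(x-t)
$$
in the variables $v,t,x,y$. The first equation is quadratic in $t$ and the second in $v$. Both quotients are thus uniruled, and $h^{3,0}(X)=0$.

A surface through a very general point of $X$ either dominates $B$ or is elliptic over a curve of genus at least two. In both cases it has $p_g>0$. So $X$ is not covered by surfaces of geometric genus zero.
\end{example}

\begin{thebibliography}{99}

\bibitem{BV} L. Barbieri-Viale, \emph{On a numerical criterion for balanced threefolds}, arXiv:2612.14066.

\bibitem{BKL} S. Bloch, A. Kas, D. Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compositio Math. 33 (1976), 135--145.

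\bibitem{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{DS} M. Dettweiler, C. Sabbah, \emph{Hodge theory of the middle convolution}, Publ. RIMS 49 (2013), 761--800.

\bibitem{Fu} T. Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan 30 (1978), 779--794.

\bibitem{GG} S. Gorchinskiy, V. Guletski\u\i, \emph{Motives and representability of algebraic cycles on threefolds over a field}, J. Algebraic Geom. 21 (2012), 347--373. Numbering as in the arXiv version.

\bibitem{Ka} N. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem{Ko} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. 124 (1986), 171--202.

\bibitem{LLL} Y. H. J. Lam, A. Landesman, D. Litt, \emph{Finite braid group orbits on $SL_2$-character varieties}, preprint, 2023.

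\bibitem{OA} OpenAI, \emph{Bloch's conjecture for surfaces with $p_g=0$}, preprint, 24 September 2026, github.com/openai/math, entry 040.

\bibitem{RS} W. Raskind, M. Spiess, \emph{Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields}, Compositio Math. 121 (2000), 1--33.

\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}

\end{document}
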